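\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}{\mathsf{t}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\numberwithin{equation}{section}
\begin{document}
\title[Whitney approximation on Hilbert space]{Whitney's approximation theorem fails for real-valued functions on Hilbert space}
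\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Real analytic, smooth approximation, fine topology, Hilbert space.}

\begin{abstract}
Let $k\geq 60$. We construct a real-valued function $f$ on separable Hilbert space, with bounded support and uniformly continuous derivatives up to order $k$, such that $\sup\|D^kf-D^kg\|\geq 1$ on the unit ball for every function $g$ of class $C^{k+1}$. No uniform bound on $D^{k+1}g$ is assumed. In particular $f$ cannot be approximated together with its first $k$ derivatives by real analytic functions, or by $C^\infty$ functions. This answers in the negative a question of Azagra, Fry and Keener.
\end{abstract}

\maketitle

\section{Introduction and main results}

By a theorem of Whitney \cite{W}, if $f$ is a $C^k$ function on $\R^n$ and $\eps:\R^n\to(0,\infty)$ is continuous, then some real analytic $g$ satisfies $\|D^jf(x)-D^jg(x)\|\leq\eps(x)$ for all $x$ and all $j\leq k$. One says that $g$ is a $C^k$-fine approximation of $f$. Kurzweil \cite{K} extended the case $k=0$ to separable Banach spaces with a separating polynomial, the first example of which is $\ell_2$. Azagra, Fry and Keener \cite[Question two]{AFK1} asked whether the whole of Whitney's theorem holds on spaces with a separating polynomial, and pointed out that this was unknown even for Hilbert space.

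The first order theory is by now well developed. Moulis \cite{M} obtained $C^1$-fine approximation by $C^\infty$ functions on $\ell_2$, and H\'ajek and Johanis \cite{HJ} treated much more general separable spaces. Analytic approximation with control of the Lipschitz constant was achieved in \cite{AFK1}, and was applied in \cite{AFK2} to functions with a uniformly continuous derivative. Recently Wang \cite{Wa} has proved $C^1$-fine analytic approximation on every Hilbert space.

For higher derivatives, Moulis \cite{M} showed that a function of class $C^{2k-1}$ on $\ell_2$ has $C^k$-fine approximations of class $C^\infty$. In the other direction, Nemirovskii and Semenov \cite{NS} showed that one cannot in general approximate by functions whose higher derivatives are {\em uniformly} continuous, and Wells \cite{We} showed that Whitney's {\em extension} theorem fails for $C^3$ functions on $\ell_2$. These negative results do not decide the question above. An analytic function on $\ell_2$ need only have locally bounded derivatives, and the theorems of Kurzweil and Moulis depend on this freedom.

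We will prove that the answer is nevertheless negative.

\begin{theorem}\label{main}
Let $k\geq 60$, and let $B$ be the open unit ball of the real space $\ell_2$. There is a $C^k$ function $f:\ell_2\to\R$, with bounded support and with bounded, uniformly continuous derivatives up to order $k$, such that
$$
\sup_{x\in B}\|D^kf(x)-D^kg(x)\|\geq 1\qquad\text{for every } g\in C^{k+1}(B).
$$
\end{theorem}

Composing $f$ with a projection, and restricting $g$ to its range, we get the following.

\begin{theorem}
Let $k\geq 60$ and let $X$ be a Banach space containing a complemented copy of $\ell_2$, for instance an infinite-dimensional Hilbert space or $L_p[0,1]$ with $1<p<\infty$. There is $f\in C^k(X)$ such that no $C^{k+1}$ function $g$, and in particular no real analytic one, satisfies $\|D^kf-D^kg\|\leq1$ on $X$.
\end{theorem}

Thus the class $C^{2k-1}$ in Moulis' theorem cannot be replaced with $C^k$. The number $60$ comes from an interpolation estimate in Lemma \ref{transfer} which we have not tried to optimize. We make no claim about the orders $2\leq k<60$.

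Several of our tools are borrowed. Lemma \ref{param} combines Lindeberg's replacement method, whose use here is in the spirit of \cite{NS,We}, with the $\ell_1$ embeddings of homology covers of graphs due to Arzhantseva, Guentner and \v{S}pakula \cite{AGS}; see also Ostrovskii \cite{O}. The passage from a Lipschitz map to a linear one by averaging goes back to Lindenstrauss \cite{L}. The standard concentration inequalities and net arguments that we use can be found in \cite{V}.

\section{A brief outline of the proof}

The construction involves many parameters, so we first describe it informally.

If $g\in C^{k+1}$, then $D^{k+1}g$ is bounded near every compact set. Given $g$ close to $f$, we have to find a compact set near which this fails. Since $D^kf$ is almost constant on small balls, the closeness of $g$ to $f$ says little at small scales. We will use it only once, at unit scale. From then on we use only the boundedness of the first $k$ derivatives of $g$.

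The function $f$ is built in levels. A level is a function $F(u,w)$, with $u\in\R^N$, such that $F(u,\cdot)$ runs through a compact convex set of functions of $w$. We parametrize this set so that {\em every} $G(u,y)$ with bounded $k$-th derivative induces a linear operator $T$ from functions of $w$ to functions of $y$, bounded for the supremum norms (Lemma \ref{param}).

Each $u$ determines $Q$ quartic polynomials, one for each of $Q$ colours, and these polynomials have random peaks. Say that $G$ {\em sees the peaks} if its fourth derivative in $y$ at $(u,0)$ can tell the peaks of one colour from those of another. Such a $G$ has a huge derivative of order $k+1$ in $u$.

The variable $y$ is split into many groups, placed at decreasing scales. A group consists of $n$ data vectors and a much smaller vector, the certificate, which assigns colours to certain triples of data vectors. Because $T$ is bounded, it acts almost like a positive operator on one of the groups. Positivity forces $T$ to respond to the colour of some triple. The certificate is too small to affect this response, so it can be removed. Thus $G$ recognizes the colour from the data alone, through its fourth derivative in the directions of the last two vectors of the triple (Proposition \ref{key}).

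Now we let the first vector of each triple encode the parameter $u$ of the next level, and the other two a peak of the assigned colour. Recognizing the colour then means seeing the peaks of the next level, on a smaller ball. The data vectors are indexed by finite trees, so each of them supports only finitely many repetitions of this argument. An argument with countable ordinals produces an infinite sequence of repetitions, and with it the compact set.

\section{Notation and basic definitions}

We fix $k\geq60$. The letter $C$ denotes constants depending only on $k$. Hilbert spaces other than $\R^N$ are complex and separable, but derivatives are always real Fr\'echet derivatives. We write $\|G\|_j=\max_{i\leq j}\sup\|D^iG\|$, and $\cK$ for the complex $\ell_2$. We fix a smooth $\eta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. If $w\in X\otimes Y$ and $\xi\in X$, then $w^\xi\in Y$ is the partial inner product of $w$ with $\xi$.

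If $\|G\|_k\leq2$ on a unit ball, the Landau--Kolmogorov inequality gives
\begin{equation}\label{LK}
\|D^jG(y)\|\leq C\|G\|_0^{1-j/k}\qquad(|y|\leq1/2).
\end{equation}
We put $\cL_\xi G=\frac14(D^2G[\xi,\xi]+D^2G[\ii\xi,\ii\xi])$. This is a Hermitian quadratic form in $\xi$, and for $|\xi|=1$
\begin{equation}\label{levi}
\tfrac14\textstyle\sum_{t=0}^3G(y+r\ii^t\xi)=G(y)+r^2\cL_\xi G(y)+O(r^3\sup\|D^3G\|).
\end{equation}

A {\em form} on $X\times Y$ is a real function $Z(a,b)$ which is a bounded Hermitian quadratic form in each variable. Forms are ordered pointwise, and $\|Z\|=\sup_{|a|=|b|=1}|Z(a,b)|$. In finite dimensions we identify the forms with $\cH(X,Y)=\Herm X\otimes\Herm Y$. We write $[a,b]=aa^*\otimes bb^*$ and $\mathbf 1=I\otimes I$, and $Z(a)\in\Herm Y$ is the matrix of $Z(a,\cdot)$. A form extends to $(X\otimes\cK)\times(Y\otimes\cK)$ by $Z(x,x')=\sum_{p,q}Z(x^{e_p},x'^{\,e_q})$; this preserves norm and order.

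In $\C^d$, let $(\mathbf e_p)$ list the vectors $e_q$ and $(e_q+\ii^te_{q'})/\sqrt2$, $q<q'$. There are at most $2d^2$ of them, and every Hermitian matrix can be written
\begin{equation}\label{frame}
H=\textstyle\sum_p\xi_p(H)\,\mathbf e_p\mathbf e_p^*,
\end{equation}
where $\pm\xi_p(H)$ is the real or imaginary part of an entry of $H$. Hence a form is $Z=\sum_p\mathbf e_p\mathbf e_p^*\otimes Z_p$ with $\|Z_p\|\leq C\|Z\|$.

A {\em register} is a space $Y=\C^{d_1}\otimes\dots\otimes\C^{d_p}$, where each $d_l$ is sufficiently large in terms of $p$, of its predecessors, and of the other parameters fixed before it. Its {\em standard random vector} is $b=b_1\otimes\dots\otimes b_p$, with the $b_l$ independent and uniform in $d_l^{-1/2}\{\pm1,\pm\ii\}^{d_l}$. We regard $\cM_l=\E[b_lb_l^*\otimes b_lb_l^*]$ as an operator on $\Herm\C^{d_l}$, with the Hilbert--Schmidt inner product. If $H_{\rm off}$ is the off-diagonal part of $H$, then
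$$
\cM_lH=d_l^{-2}(H_{\rm off}+(\tr H)I).\qquad\text{We put}\quad\Sigma_lH=d_l^{-1}(H+(\tr H)I).
$$
These operators commute, and $\cM_l\leq\Sigma_l/d_l$. With $\Sigma=\bigotimes\Sigma_l$ and $D=\dim Y$, expansion of the product gives, for unit $x\in Y$,
\begin{equation}\label{fourth}
\langle\Sigma\,xx^*,xx^*\rangle\leq2^p/D,\qquad\E|\langle x,b\rangle|^4\leq2^p/D^2.
\end{equation}

\section{Preliminary results}

\subsection{Parametrizing a convex set}

\begin{lemma}\label{param}
Let $B$ be a compact convex subset of a finite-dimensional normed space, and $0<\tau<1$. There exist a map $E:\R^N\to B$ with bounded derivatives of every order, a cube $U\subset\R^N$, and a Borel map $v\mapsto\mu_v$ from $B$ into a finite set of finitely supported probability measures on $U$, such that:
\begin{enumerate}
\item $\|D^jE\|\leq\tau$ for $1\leq j<k$, and $\|D^kE\|\leq C$.
\item $\|E-v\|\leq\tau$ on the support of $\mu_v$.
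\item For $j\in\{k,k+1\}$ and $G\in C^j(U)$,
$$
\Big|\int G\,d\mu_v-\int G\,d\mu_{v'}\Big|\leq C(\|v-v'\|+\tau)\,\tau^{j-k}\sup\|D^jG\|.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta=\tau/10$ and $R=1+\operatorname{diam}B$. Take a finite $\delta$-net of $B$, and join any two of its points $v,v'$ by a path with $\lceil\|v-v'\|/\delta\rceil$ edges of length $\delta$. This metric graph $\Gamma_0$ has a natural $1$-Lipschitz map into $B$. As free groups are residually finite, $\Gamma_0$ has a finite connected cover $\Gamma_1$ with no cycle of length at most $100R$.

Fix a vertex $t_0$ of $\Gamma_1$. Let the vertices of $\Gamma$ be the sets $S$ of edges of $\Gamma_1$ whose boundary modulo $2$ is $t_0+t$ for some vertex $t$. Join $S$ to $S\triangle\{e\}$ whenever $t\in e$. Then $\Gamma$ is a finite cover of $\Gamma_1$; let $p:\Gamma\to B$ be the induced map. Identify $S$ with $\delta1_S\in\ell_1^J$, where $J$ is the number of edges of $\Gamma_1$. If two vertices $S,S'$ are at $\ell_1$ distance at most $100R$, then $S\triangle S'$ has no cycle and so is a path. Their $\ell_1$ distance then equals their distance $d$ in $\Gamma$.

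Let $\varrho(z)$ be the distance from $z\in\ell_1^J$ to the vertex set, and suppose $\varrho(z)\leq2R$. The vertices $t$ with $\|z-t\|\leq10R$ span a subtree of $\Gamma$. On it put
$$
h_z(s)=\max_t\big(d(s,t)-2\|z-t\|\big).
$$
Comparison with a nearest vertex shows that only those $t$ with $\|z-t\|\leq3\varrho(z)$ matter. Let $c(z)$ minimize $h_z$. In each direction from $c(z)$ some term attaining the maximum increases, so $h_z(s)=h_z(c(z))+d(s,c(z))$. For nearby $z,z'$ it follows that
$$
d(c(z),c(z'))\leq\sup|h_z-h_{z'}|\leq2\|z-z'\|.
$$
Also $c$ fixes the vertices. For a fixed $v_*\in B$, the map $v_*+(1-\varrho/R)_+(p\circ c-v_*)$ is therefore $3$-Lipschitz from $\ell_1^J$ to $B$. Mollifying it, we get a $3$-Lipschitz $\Psi:\ell_1^J\to B$, with bounded derivatives, which is within $\delta$ of $p$ at the vertices.

Let $L$ be a large integer, $\rho=(\delta/L)^{1/k}$ and $N=JL$. Define $z:\R^N\to\ell_1^J$ by
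$$
z_e(u)=\rho^k\sum_{i=1}^L\sin^2(\pi u_{e,i}/2\rho).
$$
Then $\|Dz\|\leq C\rho^{k-1}\sqrt N$, which tends to $0$ as $L\to\infty$, and $\|D^jz\|\leq C\rho^{k-j}$ for $2\leq j\leq k$. So $E=\Psi\circ z$ satisfies (1) for large $L$.

Let $\beta_0$ and $\beta_1$ give mass $2^{-k}\binom{k+1}{q}$ to $q\rho$, for the even and the odd $q\in\{0,\dots,k+1\}$ respectively. To a vertex $S$ attach the product measure with factor $\beta_1$ in the coordinates $(e,i)$ with $e\in S$, and $\beta_0$ in the others. On its support $z=\delta1_S$. Since $\beta_0-\beta_1$ is a multiple of a finite difference of order $k+1$, changing one factor changes the integral of $G$ by at most $C\rho^j\sup\|D^jG\|$. Crossing an edge takes $L$ changes, and so costs at most $C\delta\rho^{j-k}\sup\|D^jG\|$.

Let $\mu_v$ be the average of these measures over the fibre of a net point nearest to $v$. An edge of $\Gamma_0$ lifts to a bijection between two fibres, so (2) and (3) follow once $\rho\leq\tau$.
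\end{proof}

\subsection{Coherent states}

We will have to place $\R^N$ inside a small ball, with bounds independent of $N$. Let $\mathcal F_N$ be the symmetric Fock space over $\C^N$, with annihilation operators $\mathsf a(h)$ and number operator $\mathsf n$. The operators $\mathsf W(u)=\exp(\mathsf a^*(u)-\mathsf a(u))$ form a unitary representation of $\R^N$. Let $\gamma(u)$ be the image of the vacuum under $\mathsf W(u)$. Then $|\gamma|=1$ and $\|\gamma\|_{k+1}\leq C$. The next lemma recovers $u$, within a short list, from any vector correlated with $\gamma(u)$.

\begin{lemma}\label{decode}
For $0<c<1$ there is $R\geq1$, depending only on $c$ and $k$, with the following property. To each $z\in\mathcal F_N\otimes\cK$ one can assign a positive measure $\nu_z$ on $\R^N$ so that:
\begin{enumerate}
\item On each ball of radius $1/R$ we have $\nu_z=\sum_{p\leq R}\alpha_p(z)\delta_{u_p(z)}$, where $0\leq\alpha_p\leq1$ and the derivatives of $\alpha_p,u_p$ of orders $1,\dots,k+1$ are bounded by $R$.
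\item If $|z|\leq1$ and $|z^{\gamma(u)}|\geq c$, then $\nu_z\{u':|u'-u|\leq R\}\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|z|<3$, $0<s\leq1/2$ and $q=1-s$. Put
$$
H_s(u)=\langle q^{\mathsf n}\mathsf W(u)^*z,\mathsf W(u)^*z\rangle=\sum_nq^n|z_n|^2,\qquad\Delta=H_{s/2}-H_s+s,
$$
where $z_n$ is the $n$-particle component of $\mathsf W(u)^*z$. Note that $s\sum(n+1)q^n|z_n|^2\leq C\Delta$.

Differentiation in a unit direction $h$ is commutation with $\mathsf a^*-\mathsf a$, where $\mathsf a=\mathsf a(h)$. The first two commutators with $q^{\mathsf n}$ are
$$
s(\mathsf a^*q^{\mathsf n}+q^{\mathsf n}\mathsf a),\qquad-2sq^{\mathsf n}+s^2(\mathsf a^{*2}q^{\mathsf n}+2\mathsf a^*q^{\mathsf n}\mathsf a+q^{\mathsf n}\mathsf a^2).
$$
The $j$-th is a combination of operators $s^{(j+p+p')/2}\mathsf a^{*p}q^{\mathsf n}\mathsf a^{p'}$ with $p+p'\leq j$, each of norm $O(s^{j/2})$. Use the variable $x=\sqrt s\,u$. Then $H_s$ and $\Delta$ have derivatives in $(x,z)$ up to order $k+3$ bounded by $C$, and
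$$
|D_xH_s|\leq C\sqrt\Delta,\qquad\|D_x^2H_s+2H_sI\|\leq C\Delta.
$$

Fix $\delta$ small in terms of $c$. Call a critical point $x$ of $H_s$ {\em good} if $H_s>c^2/8$ and $\Delta<3\delta$ there. At a good point $D_x^2H_s\leq-c^2I/8$. So good points are $c^2/C$-separated, and by the implicit function theorem they move smoothly with $z$, with uniform bounds.

There are at most $C/c^2$ good points. Indeed, let $P_x$ be the spectral projection of $\mathsf W(u)\mathsf n\mathsf W(u)^*$ for $[0,\sqrt\delta/s]$. At a good point $|P_xz|^2\geq H_s-C\sqrt\delta\geq c^2/16$. The symmetric operator $\mathsf x=\sqrt s(\mathsf a+\mathsf a^*)/2$ satisfies $\|(\mathsf x-\langle x,h\rangle)P_x\|\leq C\delta^{1/4}$. Taking $h$ parallel to $x-x'$, we get $|x-x'|\,\|P_xP_{x'}\|\leq C\delta^{1/4}$. Hence the vectors $P_xz/|P_xz|$ are almost orthogonal, while each has inner product at least $c/4$ with $z$. This bounds their number.

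Give each good point a weight which is a smooth function of $(H_s,\Delta,|z|)$ with values in $[0,1]$. We take it equal to $1$ if $H_s\geq c^2/2$, $\Delta\leq\delta$ and $|z|\leq1$, and to $0$ if $H_s\leq c^2/4$, $\Delta\geq2\delta$ or $|z|\geq2$. Let $\nu_z$ be the sum of these masses, placed at the points $u=x/\sqrt s$, over $s=2^{-p}$ with $p_0<p\leq2p_0$. This gives (1).

In the situation of (2), $H_s(u)$ is monotone in $s$ and lies in $[c^2,1]$. So $\Delta(u)\leq2/p_0$ for one of our values of $s$. If $p_0$ is large, the estimates above give a critical point of weight $1$ within $Cc^{-2}p_0^{-1/2}$ of $\sqrt s\,u$.
\end{proof}

\subsection{Averaged derivatives}

Let $v$ be a random vector in a finite-dimensional space $V$. Let $\mathcal Y$ be a space of forms, or of Hermitian matrices with the operator norm. Given a linear map $\iota:\mathcal Y\to V$, a symmetric operator $\cM$ on $\mathcal Y$, and a bounded Borel map $\Pi:V\to\mathcal Y$, the {\em averaged derivative of $\Pi$ along $\iota$} is
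$$
\av_v(\Pi)=\Tr\big(\cM\circ D_Z|_{Z=0}\,\E\,\Pi(v+\iota Z)\big).
$$
The law of $v$ will always be smooth in the directions of $\iota$, so that $\av_v$ is integration against a signed measure carried by its support. We call the norm of the functional $\av_v$ its {\em cost}. The cost is subadditive in $\iota$, and does not increase if an independent vector is added to $v$.

When $\cM$ is not specified, $\mathcal Y=\cH(X,Y)$ for two registers with independent standard vectors $a,b$, and $\cM=\E\,[a,b]\otimes[a,b]$. Then
$$
\av_v(\Pi)=\E_{a,b}\,\tfrac{d}{dt}\big|_{t=0}\E_v\,\Pi(v+t\iota[a,b])(a,b).
$$
In the rest of this section $X=\bigotimes_{l\leq i}\C^{d_l}$ and $Y=\bigotimes_{l\leq p}\C^{d_l}$, with $0\leq i<p$ or $i=p=0$, and $D=\dim Y$.

\begin{lemma}\label{noise}
There is a random $Z\in\cH(X,Y)$, with a smooth density and $\|Z\|\leq1$, such that for every unit $a\in X$ the averaged derivative along $H\mapsto aa^*\otimes H$ of any $\Pi:\cH(X,Y)\to\Herm Y$ satisfies
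$$
|\av_Z(\Pi)|\leq C\beta\,\big(\E\,D^{-1}\tr\Pi(Z)^2\big)^{1/2}
$$
in each of these cases:
\begin{enumerate}
\item $\cM=\E[bb^*\otimes bb^*\,|\,b_1,\dots,b_l]$ and $\beta=d_1\cdots d_l$, where $0\leq l\leq p$;
\item $\cM=D^{-2}\Id$ and $\beta=1$;
\item $\cM=\E[bb^*\otimes bb^*]-D^{-2}\Id$ and $\beta=d_1^{-1/2}$, where $p\geq1$.
\end{enumerate}
The gradient of the density has $L^1$ norm at most $CD^C$.
\end{lemma}

\begin{proof}
The case $p=0$ is clear. Otherwise, first let $Z$ be Gaussian with covariance $\Id\otimes\Sigma$. For unit $a$, the matrix $Z(a)$ has covariance $\Sigma$. It is therefore distributed as $D^{-1/2}\sum_{S\subset\{1,\dots,p\}}I_S\otimes H_S$, where the $H_S$ are independent standard Gaussian Hermitian matrices on the factors outside $S$. Hence $\E\|Z(a)\|\leq C\prod(1+d_l^{-1/2})\leq C$. By \eqref{fourth}, Gaussian concentration and a net in the sphere of $X$, we have $\|Z\|\leq C$ outside an event of probability $e^{-\sqrt D}$.

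Integration by parts gives $\av_Z(\Pi)=\E\langle\Pi(Z),\cM\Sigma^{-1}Z(a)\rangle$. So the inequality holds with $\beta^2=D\Tr(\cM\Sigma^{-1}\cM)$. In case (1) this is a product, to which a conditioned factor contributes at most $d_l^2$, and any other at most $\Tr\cM_l=1$. In cases (2) and (3), $\cM$ commutes with $\Sigma$ and $|\cM|\leq\Sigma/D$, so $\beta^2\leq\Tr|\cM|$. In case (2) this is $1$. In case (3) the two terms of $\cM$ are positive with trace $1$, and agree on the tensor product of the off-diagonal subspaces. Thus $\Tr|\cM|\leq2(1-\prod(1-1/d_l))\leq C/d_1$.

Now multiply the density by $\eta(\|Z\|/C)^2$ and normalize it. The derivative of the cutoff adds at most $C\sqrt D\,e^{-\sqrt D/2}$ to $\beta$. Finally divide $Z$ by a constant and mollify.
\end{proof}

We call $Z$ a {\em noise}. By (1), averaged over $a$, the cost along the identity of $\cH(X,Y)$ is at most $C$. If the first $l$ factors of $a$ and $b$ are held fixed, the cost is at most $Cd_1\cdots d_l$.

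\begin{lemma}\label{interp}
Consider an averaged derivative with the default $\cM$, or with $\mathcal Y=\Herm Y$ and $\cM=D^{-2}\Id$. Suppose that its cost is at most $\Lambda$, and that $\|\Pi(v+\iota Z)-\Pi(v)\|\leq\varpi$ almost surely whenever $\|Z\|\leq1/\Lambda$. Then $|\av_v(\Pi)|\leq C\Lambda\varpi$.
\end{lemma}

\begin{proof}
Let $v'=v+\iota Z/\Lambda$, with $Z$ an independent noise. The cost of $\av_v$ gives $|\av_v(\Pi)-\av_{v'}(\Pi)|\leq\Lambda\varpi$. To estimate $\av_{v'}(\Pi)$, condition on $v$, subtract $\Pi(v)$, and apply Lemma \ref{noise}.
\end{proof}

\subsection{Random forms with planted peaks}

Let $i\geq1$, $d=\dim X$ and $S=\lceil d^{3/2}\rceil D$. For $s\leq S$ take independent standard vectors $a_s\in X$ and complex Gaussian vectors $g_s\in Y$ with covariance $I/D$. Given an integer $Q\geq2$ and an independent noise $Z$, put
\begin{equation}\label{planted}
A^\circ=\sum_{s\leq S}a_sa_s^*\otimes(g_sg_s^*-I/D),\qquad A=A^\circ+(Z+5\cdot\mathbf 1)/Q.
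\end{equation}
Below, $o(1)$ tends to $0$ as $d_1\to\infty$ with $Q$, $L$, $p$ fixed.

\begin{lemma}\label{peaks}
{\rm(1)} Outside an event of probability $e^{-\sqrt D}$ we have $|g_1|=1+o(1)$ and $A^\circ\geq[a_1,g_1]-\mathbf 1/Q$, and a sum of $Q$ independent copies of $A^\circ$ has norm at most an absolute constant $C_0$.

{\rm(2)} Let $\Pi:\cH(X,Y)\to\cH(X,Y)$ be bounded by $1$. It may depend on the $a_s$, and on other variables independent of $Z$ and the $g_s$. Suppose that, outside an event of probability $Le^{-\sqrt D}$,
$$
\|\Pi(A')-\Pi(A'')\|\leq L\|A'-A''\|^{1-4/k}+1/D
$$
for all $A',A''$ within $2/Q$ of $A^\circ+5\cdot\mathbf 1/Q$. Then, with $a,b$ independent standard vectors and $\av_A$ taken along the identity,
$$
\frac1S\sum_s\E\,\Pi(A)(a_s,g_s)-\E\,\Pi(A)(a,b)=\E\,\av_A(\Pi)+o(1).
$$
\end{lemma}

\begin{proof}
By Hoeffding's inequality we may assume that the empirical second and fourth moments of the $a_s$ are within $D^{-1/5}$ of their means. By \eqref{fourth}, $\sum_s|\langle x,a_s\rangle|^4\leq2^{p+1}S/d^2=o(D)$ for all unit $x$.

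We use the tail bounds of \cite[Lemma 1]{LM}. For real weights $\alpha_s$ and unit $y$, with probability at least $1-4e^{-t}$,
$$
\Big|\sum\alpha_s\big(|\langle y,g_s\rangle|^2-1/D\big)\Big|\leq C(\|\alpha\|_2\sqrt t+\|\alpha\|_\infty t)/D.
$$
If the weights are nonnegative, the second term is not needed in the lower bound. Take $t=CD$ and nets of fixed mesh in the two spheres. For any given $|c_s|\leq1$ we obtain
\begin{equation}\label{normbound}
\Big\|\sum c_s\,a_sa_s^*\otimes(g_sg_s^*-I/D)\Big\|\leq C_0
\end{equation}
with probability at least $1-e^{-D}$. The same holds with $QS$ terms. Nets of mesh $1/(CQ)$ and the lower tail bound show that the terms of $A^\circ$ with $s\geq2$ have sum at least $-\mathbf 1/(2Q)$. This proves (1).

For (2), let $\overline\Pi(A^\circ)=\E_Z\Pi(A)$. Write $H\circ W=(HW+WH)/2$, and let $H$ run through an orthonormal basis of $\Herm Y$. Gaussian integration by parts in $g_s$ shows that the left side of the identity in (2) is, up to $o(1)$,
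\begin{equation}\label{stein}
\frac1{SD}\,\E\sum_{s,H}\tr\Big(H\,\big(\partial_{a_sa_s^*\otimes(H\circ g_sg_s^*)}\overline\Pi\big)(a_s)\Big).
\end{equation}
Since $\|D\overline\Pi\|\leq CD^C$, the exceptional events contribute $o(1)$.

If we replace $g_sg_s^*$ by $I/D$ in \eqref{stein}, we get the averaged derivative of Lemma \ref{noise}(2), averaged over $a=a_s$. It is a quartic polynomial in $a$ bounded by $CQ$ on the sphere, so we may average over a standard $a$ instead. By Lemma \ref{noise}(3) the result is $\E\,\av_A(\Pi)+o(1)$.

It remains to bound the error of this replacement. Expand the argument $a_sa_s^*$ by \eqref{frame}; its coefficients $\xi_{s,q}$ are at most $1/d$ in modulus. The error is then the sum over $q$ of the averaged derivatives of $\Pi(\cdot)(\mathbf e_q)$, with $\cM=D^{-2}\Id$ and $A^\circ$ fixed, along
$$
H\mapsto W_q\circ(I\otimes H),\qquad W_q=\frac DS\sum_s\xi_{s,q}\,a_sa_s^*\otimes(g_sg_s^*-I/D).
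$$
By \eqref{normbound}, $\|W_q\|\leq Cd^{-5/2}$. Write $W_q=\sum_{q'}\mathbf e_{q'}\mathbf e_{q'}^*\otimes W_{qq'}$. The symmetric operator $H\mapsto W_{qq'}\circ H$ can be moved onto $\Pi$, so Lemma \ref{noise}(2) bounds the cost by $\Lambda=CQd^{-1/2}$. Lemma \ref{interp} applies with $\varpi=Ld^{-2(1-4/k)}+1/D$. Summing over $q$, the error is at most $CQLd^{-1/2+8/k}=o(1)$.
\end{proof}

\section{The proof of the main result}

\subsection{One level of the construction}

A level is built from an integer $Q\geq2$ and numbers $\eps,\sigma\in(0,1)$.

\medskip
\noindent{\em Constants.} Take $C$ large, and put $C_*=C/\eps$, $C_1=C_0+7$ and $\sigma_1=\sigma/(16C_*)$. For an integer $n$ put
$$
\kappa_1=\frac\sigma8,\qquad\eps_1=\frac{\eps}{Cn^2},\qquad K_1=\Big(\frac{Cn}{\eps_1\kappa_1}\Big)^{1/(k-4)},
$$
$$
c_0=\frac{\sigma_1}{8K_1^2},\qquad c_1=\frac{\sqrt{c_0}}{2K_1},\qquad c_2=\frac{c_0^2}{16K_1^4}.
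$$
Since $K_1^4=O(n^{12/(k-4)})$, we can fix a large $n$ with $nc_1^2\geq n^{2/3}$.

We also fix a set $\cE$ of triples $l_1<l_2<l_3$ in $\{1,\dots,n\}$, no two with the same $(l_2,l_3)$, such that every set of at least $n^{2/3}$ indices contains one. To obtain it, choose $l_1\leq n$ at random for each pair $l_2<l_3$, and keep the triple if $l_1<l_2$. A set of $s=\lceil n^{2/3}\rceil$ indices contains no triple with probability at most $\exp(-\binom s3/n)<n^{-s}$.

Let $R$ be given by Lemma \ref{decode} for $c_1$, and let $R'=2C_1R^2$. For an integer $Q'$ put
$$
\kappa_2=\frac{c_2\sigma}{8n^2},\qquad\eps_2=\frac{\eps}{CR'n^3Q'},\qquad K_2=\Big(\frac{Cn}{\eps_2\kappa_2}\Big)^{1/(k-4)}.
$$
As $K_2^4=o(Q')$, we can choose $Q'$, and then an integer $M$, so that $K_2\geq4K_1$ and
\begin{equation}\label{QM}
n^2R'K_2^4C_*\,(1/Q'+1/M)\leq c_2\sigma/2000.
\end{equation}
Let $\Theta=\{1,\dots,Q'\}^{\cE}$ be the set of {\em colourings} of $\cE$.

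A {\em slot} is a pair $(m,l)$ with $m\leq M$ and $l\leq n+1$. We call $m$ its {\em group}. It is a {\em data slot} if $l\leq n$, and a {\em certificate slot} otherwise. In lexicographic order we choose scales $r_{m,l}$, each sufficiently small in terms of everything fixed before it, with $d_{m,l}=r_{m,l}^{-5}$ an integer. Put $\cR_{m,l}=\bigotimes_{t\leq l}\C^{d_{m,t}}$.

We write $o(1)$ for errors which this choice makes as small as we like, even after summation over all slots. At a given slot, $C_-$ denotes constants that may depend on the earlier choices. We omit the index $m$ when the group is understood. After all the scales we choose a small $\eps'>0$.

\medskip
The following definition describes what a level receives from the next one.

\begin{definition}
An admissible datum consists of a Hilbert space $\cO$, a countable set $\Omega$ of labels, a colouring $\vartheta_\omega\in\Theta$ and unit vectors $o_1(\omega),\dots,o_n(\omega)\in\cO$ for each $\omega\in\Omega$, and $C^k$ functions $\Phi_{e,\theta}(z,x,x')$, for $e\in\cE$ and $\theta\leq Q'$, defined for $z,x,x'\in\cO\otimes\cK$ with $|x|,|x'|\leq1$. We require:
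\begin{enumerate}
\item[(A1)] For each $z$ there is a smooth function of $z'$ near $z$, with values in the forms in $(x,x')$ and $C^k$ norm at most $R'$, whose derivatives of orders $0,\dots,k$ at every point $(z,x,x')$ are within $\eps'$ of those of $\Phi_{e,\theta}$.
\item[(A2)] $\Phi_{e,\theta}\geq-\eps'$ and $\sum_\theta\Phi_{e,\theta}\leq R'|x|^2|x'|^2+\eps'$.
\item[(A3)] If $e=(l_1,l_2,l_3)$, $|z|\leq1$ and $|z^{o_{l_1}(\omega)}|\geq c_1$, then
$$\Phi_{e,\vartheta_\omega(e)}(z,x,x')\geq|x^{o_{l_2}(\omega)}|^2\,|x'^{\,o_{l_3}(\omega)}|^2-\eps'.$$
\end{enumerate}
\end{definition}

By (A1), in any pointwise estimate of derivatives up to order $k$ we may treat $\Phi_{e,\theta}$ as a form in $(x,x')$. The error tends to $0$ with $\eps'$, and we will not display it.

Given a datum, consider the variable $w=(w_{m,l})$, where $w_{m,l}\in\cR_{m,l}\otimes\cO\otimes\cK$ for $l\leq n$ and $w_{m,n+1}\in\cR_{m,n+1}\otimes\ell_2(\Omega)\otimes\cK$. Write $w=(x,x')$, separating data slots from certificate slots, and restrict to $|x|,|x'|\leq1$. Let $\mathcal A$ be the space of families $A=(A_{m,i,\vartheta})$ of forms on $\cR_{m,i}\times\cR_{m,n+1}$, with $i\leq n$ and $\vartheta\in\Theta$, under the maximum norm. Put
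$$
P_A(w)=\sum_{m,i}\sum_{\omega\in\Omega}A_{m,i,\vartheta_\omega}\big(w_{m,i}^{o_i(\omega)},w_{m,n+1}^{e_\omega}\big),\qquad\text{so that}\quad|P_A(w)|\leq\|A\||x|^2|x'|^2.
$$

\medskip
\noindent{\em Test functions.} By induction on $m$ we define finitely many functions of $w$, including a partition of unity $\{\chi_\pi\}$ of {\em generation $m$}. Generation $0$ consists of the constant $1$. A {\em sign} for group $m$ is a function $\chi=\sum\pm\chi_\pi$ formed from generation $m-1$.

Let $b_{s,l}\in d_l^{-1/2}\{\pm1,\pm\ii\}^{d_l}$, for $l\leq s\leq n+1$, be any {\em register values}. Write $b_s^l=b_{s,1}\otimes\dots\otimes b_{s,l}$, $b_s=b_s^s$ and $\mathbf b_l=(b_{s,l})_{s\geq l}$. For a pair $i<i'$ put
$$
\cH_l=\cH\Big(\bigotimes_{l<t\leq i}\C^{d_t},\ \bigotimes_{l<t\leq i'}\C^{d_t}\Big).
$$
A {\em test} consists of indices $l_0<i<i'$ and a linear map $\phi_{l_0}$ from $\cH_{l_0}$ to functions of $w$. There are two types.

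Type 1, indexed by $i\leq n$ and $\vartheta\in\Theta$. Here $l_0=0$, $i'=n+1$, and $\phi_0(Z)=P_A$, where $A_{m,i,\vartheta}=Z$ and the other entries of $A$ vanish.

Type 2, indexed by $e=(l_1,i,i')\in\cE$, $\theta\leq Q'$ and a sign $\chi$. Here $l_0=i-1$ and
$$
\phi_{l_0}([a,b])=\chi(w)\,\Phi_{e,\theta}\Big(\frac{w_{l_1}^{b_{l_1}}}{2K_1r_{l_1}},\ w_i^{b_i^{l_0}\otimes a},\ w_{i'}^{b_{i'}^{l_0}\otimes b}\Big).
$$
We impose this on a fixed basis of elements $[a,b]$ with $|a|=|b|=1$, and extend linearly. By (A1) it then holds for all unit $a,b$, up to the error we ignore. By \eqref{frame}, $\|\phi_{l_0}(Z)\|_k\leq C_-d_i\|Z\|$.

For a test of type $t$ put $K=K_t$. For $l_0<l\leq i'$, let $\mathsf p_lw$ be the list of the vectors $w_s^{b_s^l}$ with $s\in\{i,i'\}$ and $s\geq l$. Define maps on $\cH_l$ by
$$
\phi_l^\circ(Z)=\phi_{l-1}([b_{i,l},b_{i',l}]\otimes Z),\qquad\phi_l=\eta\Big(\frac{|\mathsf p_lw|}{Kr_l}\Big)\phi_l^\circ,\qquad\phi_l^\sharp=\phi_l^\circ-\phi_l,
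$$
where $b_{i,l}=1$ if $l>i$. We call $\phi_l^\sharp$ a {\em tail}. Finally put $\psi=r_i^{-2}r_{i'}^{-2}\phi_{i'}(1)$.

We write $\psi_{i,\vartheta}$ for the functions $\psi$ of type 1. Those of type 2 have the shape $\chi\psi_{e,\theta}$. Let $\Psi_m$ be the vector of all the $\psi_{i,\vartheta}$ and $\psi_{e,\theta}$, for all register values. Its range lies in a fixed cube. Take a finite smooth partition of unity on this cube, with supports of diameter at most $1/(Mn^2)$. Compose it with $\Psi_m$ and multiply by generation $m-1$. The products form generation $m$.

\medskip
\noindent{\em The convex set.} Regard all these as functions of $w$ {\em and of the admissible datum}; suprema are taken over both. Let $V_0$ be the span of the tails, the functions $\phi_{l_0}(Z)$ of type 2, and the $\chi_\pi$. An element $(A,h)$ of $V_1=\mathcal A\times V_0$ represents $P_A+h$, and we put $|(A,h)|_\infty=\sup|P_A+h|$. Each function defined above is represented in $V_1$ by its defining formula.

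On $V=V_1^Q$ use the norm $\eps^{-1}\max_\theta|v^\theta|_\infty$, plus a negligibly small multiple of some fixed norm. Let
$$
B=\Big\{(A^\theta,h^\theta)_{\theta\leq Q}:\ A^\theta\geq0,\ \Big\|\sum_\theta A^\theta\Big\|\leq C_1,\ \|h^\theta\|_k\leq\eps\Big\}.
$$
Apply Lemma \ref{param} to $B$, with $\tau$ chosen last. The resulting $N$, $U$, $E$ and $\mu_v$ do not depend on any particular datum. Write $E(u)=(A^\theta(u),h^\theta(u))_\theta$ and
$$
P_u^\theta=P_{A^\theta(u)},\qquad F^\theta(u,w)=P_u^\theta(w)+h^\theta(u)(w).
$$

\medskip
\noindent{\em The planting.} For all $\theta,m,i,\vartheta$ choose $A^\theta_{m,i,\vartheta}$ as in \eqref{planted}. The choices are independent, except that the vectors $a_s$ do not depend on $\vartheta$. Condition on the conclusions of Lemma \ref{peaks}(1), imposed for every index $s$ in place of $1$. For each $(m,i)$ this excludes an event of probability at most $D^Ce^{-\sqrt D}$, where $D=\dim\cR_{m,n+1}$, and it does not involve the noises. Then $v_0=(A^\theta,0)_\theta\in B$.

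Choose $u$ with law $\mu_{v_0}$. Let $a^\theta_{m,i}$ be the vector $a_1$ of the corresponding form. Let $g^\theta_{m,i,\vartheta}$ be its vector $g_1$, rounded to a fine finite net of the unit sphere. The {\em planting}
$$
\mathbf p=\big(u,(a^\theta_{m,i}),(g^\theta_{m,i,\vartheta})\big)
$$
takes finitely many values, and the law of $(a^\theta,g^\theta)$ does not depend on $\theta$.

\begin{proposition}\label{flat}
For every admissible datum:
\begin{enumerate}
\item At each point $(u,w)$, the derivatives of orders $0,\dots,k$ of the function $(u',w')\mapsto F^\theta(u',w')-P_u^\theta(w')$ are bounded by $C\eps$.
\item $P_u^\theta\geq0$ and $\sum_\theta P_u^\theta\leq C_1|x|^2|x'|^2$.
\item For every value of $\mathbf p$, every $\omega\in\Omega$ and $|u'-u|\leq1/\eps$,
$$
P_{u'}^\theta(w)\geq\big|w_{m,i}^{\,a^\theta_{m,i}\otimes o_i(\omega)}\big|^2\,\big|w_{m,n+1}^{\,g^\theta_{m,i,\vartheta_\omega}\otimes e_\omega}\big|^2.
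$$
\end{enumerate}
\end{proposition}

\begin{proof}
Derivatives in $w$ alone are bounded by $\|h^\theta(u)\|_k\leq\eps$. We have $\|D_u^kF^\theta\|\leq\eps\|D^kE\|\leq C\eps$. The remaining derivatives tend to $0$ with $\tau$. Part (2) follows from the definition of $B$. For (3), each planted form is at least $[a_1,g_1]+3\cdot\mathbf 1/Q$, and $\|E(u')-v_0\|\leq\tau+\tau/\eps$.
\end{proof}

\subsection{Passing from one level to the next}

We write $[\,\cdot\,]^{\theta_1}_{\theta_2}$ for the value of an expression at $\theta=\theta_1$ minus its value at $\theta=\theta_2$.

\begin{proposition}\label{key}
There is a finite set $\mathcal S$ of finitely supported signed measures on $U$ with the following property. Let $G$ be a function on $U\times B_X$ with $\|G\|_k\leq1$, where $B_X$ is the unit ball of a Hilbert space $X$. For each $m\leq M$ let $(\vartheta_m,J_{m,1},\dots,J_{m,n+1})$ be a finitely valued random variable, where $\vartheta_m$ is uniform on $\Theta$ and the $J_{m,l}:\cR_{m,l}\to X$ are linear isometries. Assume these $M$ variables and $\mathbf p$ are independent, and that for some $\theta_1,\theta_2\leq Q$
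\begin{equation}\label{hyp}
\frac1{Mn}\sum_{m,i}\E\Big[\cL_{J_{m,i}a^\theta_{m,i}}\cL_{J_{m,n+1}g^\theta_{m,i,\vartheta_m}}G(u,0)\Big]^{\theta_1}_{\theta_2}\geq\sigma.
\end{equation}
Then there are $m$, $e=(l_1,l_2,l_3)\in\cE$, colours $\theta_1',\theta_2'\leq Q'$, $\lambda\in\mathcal S$, register values $b_{m',l}\in\cR_{m',l}$, and fixed values of the $J_{m',l}$ with $m'<m$, such that
\begin{equation}\label{concl}
\Big[\E\Big(\int\cL_{J_{m,l_2}b_{m,l_2}}\cL_{J_{m,l_3}b_{m,l_3}}G(u,y)\,d\lambda(u)\ \Big|\ \vartheta_m(e)=\theta\Big)\Big]^{\theta_1'}_{\theta_2'}\geq\kappa_2,
\end{equation}
where $y=\sum_{(m',l)<(m,l_2)}r_{m',l}J_{m',l}b_{m',l}$.
\end{proposition}

The proof occupies the rest of this subsection. Put $G_v(y)=\int G(u,y)\,d\mu_v(u)$ for $v\in B$, and $G_v=0$ otherwise. By Lemma \ref{param}(3) and \eqref{LK},
\begin{equation}\label{holder}
\|D^j(G_v-G_{v'})(y)\|\leq C(\|v-v'\|+\tau)^{1-j/k}\qquad(v,v'\in B,\ |y|\leq1/2).
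\end{equation}
As $\tau$ is chosen last, its contribution will be ignored.

Given $\theta$, place $V_1$ in the $\theta$-th factor of $V$. For a random vector $v$ define
$$
T\phi(y)=\tfrac d{dt}\big|_{t=0}\,\E_v\,G_{v+t\phi}(y).
$$
Our $v$ will be $v_0$ plus linear images of independent noises. The operator $T$ is defined and linear on the span of $\mathcal A$ and these images. The second derivative in $t$ is bounded independently of $\tau$. Comparing $T\phi$ with a difference quotient of step $\sqrt\tau$, we get
\begin{equation}\label{TV}
|T\phi(y)|\leq\tfrac12C_*|\phi|_\infty+o(1).
\end{equation}

Apply Lemma \ref{peaks}(2) to each planted form, with $\Pi(a,b)=\cL_{J_{m,i}a}\cL_{J_{m,n+1}b}G_v(0)$. The H\"older condition follows from \eqref{holder}, the index $s=1$ may be averaged by symmetry, and the conditioning changes the result by $o(1)$. The term $\E\,\Pi(A)(a,b)$ is the same for $\theta_1$ and $\theta_2$. So \eqref{hyp} allows us to fix $\theta\in\{\theta_1,\theta_2\}$, and to replace $G$ by $-G$ if necessary, so that for $v=v_0$
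\begin{equation}\label{start}
\frac1{Mn}\sum_{m,i}\E\,\cL_{J_{m,i}a}\cL_{J_{m,n+1}b}\,T\big(\phi_0([a,b])\big)(0)\geq\frac\sigma2-o(1).
\end{equation}
Here $\phi_0$ is the test $(i,\vartheta_m)$ of group $m$, and $a,b$ are standard vectors. The factor of $V$ is now fixed, and we reuse the letter $\theta$ for colours up to $Q'$.

\medskip
\noindent{\em A random process.} Starting from $v=v_0$ and $y=0$, we go through the slots, adding noises to $v$ and vectors to $y$. The noises are averaged in the definition of $T$. From now on $\E$ refers to the other random choices.

At the start (for $m=0$), and after each group $m$, add to $v$ a very small independent scalar noise times each $\chi_\pi$ of generation $m$. At that moment put
$$
q_m(\pi)=T\chi_\pi(y),\qquad t_m=\sum_\pi|q_m(\pi)|.
$$
By \eqref{TV}, $t_m\leq C_*$. In group $m+1$ we use only the sign $\chi=\sum\operatorname{sgn}(q_m(\pi))\chi_\pi$, with $\operatorname{sgn}0=1$.

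At slot $l$ of a group, the values $\mathbf b_1,\dots,\mathbf b_{l-1}$ have been chosen. Write $r=r_l$ and proceed as follows.
\begin{enumerate}
\item[(i)] For each test of type 2 with $i=l$, add $r^6\phi_{l_0}(Z)$ to $v$.
\item[(ii)] Take $N_l=\lceil\exp(r^{-1/2})\rceil$ independent uniform candidates for $\mathbf b_l$, conditioned on $|\langle b_{s,l},b_{s,l}'\rangle|\leq r^{11/5}$ for all $s$ and all distinct candidates. For each test with $l_0<l\leq i'$, and each candidate, add $\lambda_l\phi_l^\sharp(Z)$ to $v$. For a test of type $t$, the amplitude is
$$
\lambda_l=\eps_t(Kr)^{k-4}\ \text{ if }l\leq i,\qquad\lambda_l=\eps_t(Kr)^{k-2}(Kr_i)^{-2}\ \text{ if }l>i.
$$
\item[(iii)] Choose $\mathbf b_l$ uniformly among the candidates, and add $rJ_lb_l$ to $y$.
\end{enumerate}
Every $Z$ here is a new noise. The event in (ii) has positive probability by Hoeffding's inequality, since $d_lr^{22/5}=r^{-3/5}$. It is invariant under coordinatewise multiplication by fourth roots of unity, so $\mathbf b_l$ is uniform and independent of the past.

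\begin{lemma}\label{inside}
The total addition $h$ satisfies $\|h\|_k\leq\eps/2$ and $|h|_\infty=o(1)$. In particular $v$ stays in $B$.
\end{lemma}

\begin{proof}
The additions in (i) have $C^k$ norm at most $C_-r$. Consider (ii) for one test. For any set of at most $r^{-11/5}$ candidates, almost orthogonality gives $\sum|\mathsf p_l\xi|^2\leq2|\xi_m|^2$, where $\xi_m$ is the part of $\xi$ in group $m$. A tail vanishes where $|\mathsf p_lw|<Kr$. So at any point at most $Cr^{-2}$ candidates contribute.

Each tail has the shape $(1-\eta(|\mathsf p_lw|/Kr))\,p_w(\mathsf p_lw)$. Put $R_1=1$ and $R_2=R'$. If $l\leq i$, then $p_w$ is a homogeneous polynomial of degree $4$ and norm at most $CR_t$. If $l>i$, it has degree $2$ and norm at most $CR_t(Kr_i)^2$. Its derivatives in the parameter $w$ are bounded by $C_-$. For type 1 these bounds hold for the sum over all $\vartheta$, because different $\vartheta$ use disjoint sets of labels.

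In the $k$-th derivative in a unit direction $\xi$, the terms in which every derivative falls on $\mathsf p_lw$ therefore total at most $C\eps_tR_t|\xi_m|^k$. All other terms, and all lower derivatives, total at most $C_-r$. In one group there are at most $2n^2$ such contributions of type 1 and $n^3Q'$ of type 2. Since $\sum_m|\xi_m|^k\leq1$, the choice of $\eps_1$ and $\eps_2$ gives the result.
\end{proof}

The next lemma compares a fourth derivative with the value of $T$ on a bounded function. Fix a group, the history before it, and its variables $\vartheta_m,J_l$. For a test and $s\in\{i,i'\}$, let $\mathcal D_{l,s}$ be $\cL_{J_sb_s}$ if $s>l$, and multiplication by $r_s^{-2}$ if $s\leq l$. With $v$ and $y$ as they stand after slot $l$, put
$$
I_l=\E\ \mathcal D_{l,i}\mathcal D_{l,i'}\,T\Big(\phi_l\Big(\Big[\bigotimes_{l<t\leq i}b_{i,t},\bigotimes_{l<t\leq i'}b_{i',t}\Big]\Big)\Big)(y).
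$$
For $l=l_0$ we take $v$ just after part (i) of slot $l_0+1$.

\begin{lemma}\label{transfer}
For a test of type $t$, at the end of the group,
$$|\E\,T\psi(y)-I_{l_0}|\leq\kappa_t+o(1).$$
\end{lemma}

\begin{proof}
We have $I_{i'}=\E\,T\psi(y)$ after slot $i'$. By \eqref{holder}, the later and much smaller changes of $v$ and $y$ alter this by $o(1)$. By the choice of $K$, it is then enough to show that
$$
|I_l-I_{l-1}|\leq CK^{4-k}/\eps_t+o(1)\qquad(l_0<l\leq i').
$$

Condition on the history before slot $l$. Then $I_{l-1}$ is an averaged derivative along $\phi_{l-1}$. This map is a restriction of $\phi_{l_0}$ minus restrictions of earlier tails, and $v$ contains a noise along each of them. For a test that started earlier, the cost is thus at most $C_-$, and part (i) changes $I_{l-1}$ by $o(1)$. After part (i), for every test and every fixed $\mathbf b_l$, Lemma \ref{noise} bounds the cost along $\phi_l^\circ$ by
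$$
\Lambda=C_-d_lr^{-6}=C_-r^{-11}.
$$
We make three changes in turn.

{\em First we move $y$.} For fixed $\mathbf b_l$, let $H(y)$ be the expression defining $I_l$, with $\phi_l^\circ$ in place of $\phi_l$, with $v$ as it stands before (ii), and without the factor $r^{-2}$ if $l\in\{i,i'\}$. By Lemma \ref{interp} and \eqref{holder}, a derivative of $H$ which involves at most five derivatives of $G_v$ is bounded by
$$
C_-\Lambda^{5/k}=C_-r^{-55/k}=o(1/r).
$$
The perturbations used in Lemma \ref{interp} stay in $B$, by Lemma \ref{inside} and the margin in the planted forms.

If $l\notin\{i,i'\}$, the bound applies to $DH$, so adding $rJ_lb_l$ to $y$ changes $H$ by $o(1)$. If $l\in\{i,i'\}$, it applies to $D^3H$. In this case $H$ does not change when $b_{l,l}$ is multiplied by $\ii$, so \eqref{levi} gives
$$
\E\,r^{-2}H(y+rJ_lb_l)=r^{-2}\,\E H(y)+\E\,\cL_{J_lb_l}H(y)+o(1).
$$
The second term on the right is $I_{l-1}+o(1)$. In the first, average over $b_{l,l}$ before the other variables. Since $\E\,b_{l,l}b_{l,l}^*=r^5I$, we have $|\E\phi_l^\circ(Z)|_\infty\leq C_-r^5\|Z\|$. Lemma \ref{interp} gives
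$$|\E H(y)|\leq C_-\Lambda(r^5/\Lambda)^{1-2/k}=C_-r^{5-32/k}=o(r^2).$$

{\em Next we add the noises of} (ii). Their supremum norm is at most $C_-r^{k-6}$. By \eqref{holder} the change is at most $C_-r^{-2}\Lambda\,r^{(k-6)(1-4/k)}=o(1)$.

{\em Finally we replace $\phi_l^\circ$ by $\phi_l$.} Condition on the candidates, indexed by $p\leq N_l$. The change is $\beta N_l^{-1}\sum_p\av^{(p)}(\Pi_p)$. Here $\beta$ is the product of the $r_s^{-2}$ with $s\in\{i,i'\}$ and $s\leq l$, and $\av^{(p)}$ is the averaged derivative along the $p$-th tail, of cost at most $C/\lambda_l$. The form $\Pi_p(v)$ is made of $j$ derivatives of $G_v$ at $y+rJ_lb_l$, for the $p$-th candidate, where $j$ is twice the number of $s\in\{i,i'\}$ with $s>l$.

Expand $\Pi_p$ at $y$ to order $k-j-1$. The remainder contributes at most $C\beta r^{k-j}/\lambda_l$. In each of the cases $l<i$, $l=i$, $i<l<i'$ and $l=i'$, this equals $CK^{4-k}/\eps_t$.

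The Taylor polynomial is a sum of at most $(Cnd_l)^k$ terms. Each is a monomial in the real coordinates of the candidate, bounded by $1$, times a map $\Pi:V\to\cH_l$ which is bounded by $C$ and does not depend on $p$. Let $Z_p$ be the noise of the $p$-th tail. Then $\av^{(p)}(\Pi)$ depends only on $\E_v(\Pi\,|\,Z_p)-\E_v\Pi$, and these functions are orthogonal for different $p$. Lemma \ref{noise} gives $\sum_p|\av^{(p)}(\Pi)|^2\leq C\lambda_l^{-2}$. So the Taylor polynomial contributes at most $C_-r^{-C}N_l^{-1/2}=o(1)$.
\end{proof}

\noindent{\em A pointwise inequality.} In group $m$, with the chosen register values and $\vartheta=\vartheta_m$, put
$$
S=\frac1n\sum_i\psi_{i,\vartheta},\qquad\Xi=\sum_{e\in\cE}\Big(\psi_{e,\vartheta(e)}-\frac1{Q'}\sum_\theta\psi_{e,\theta}\Big).
$$
We have $0\leq S\leq16K_1^4$. By (A2), $\psi_{e,\theta}\geq0$ and $\sum_\theta\psi_{e,\theta}\leq16R'K_2^4$. We claim that, for every admissible datum and every $w$,
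\begin{equation}\label{pointwise}
\Xi\geq c_2(S-\sigma_1)-16n^2R'K_2^4/Q'.
\end{equation}

It suffices to show that $S\geq\sigma_1$ implies $\psi_{e,\vartheta(e)}\geq c_0^2$ for some $e$. Let $\hat w_s=w_s^{b_s}/r_s$, and let $\mathcal I$ be the set of $i$ with $\psi_{i,\vartheta}(w)>0$. Then $|\hat w_{n+1}|\leq2K_1$, and $|w_i^{b_i^l}|\leq2K_1r_l$ for all $i\in\mathcal I$ and $l\leq i$. Since
$$
\sigma_1\leq\sum_{\omega:\,\vartheta_\omega=\vartheta}|\hat w_{n+1}^{\,e_\omega}|^2\,\frac1n\sum_{i\in\mathcal I}|\hat w_i^{\,o_i(\omega)}|^2,
$$
the inner average is at least $2c_0$ for some $\omega$ with $\vartheta_\omega=\vartheta$. So $|\hat w_i^{\,o_i(\omega)}|^2\geq c_0$ for at least $nc_1^2\geq n^{2/3}$ indices $i\in\mathcal I$. These contain a triple $e\in\cE$. Its cutoffs all equal $1$, because $K_2\geq4K_1$. Now (A3) gives $\psi_{e,\vartheta(e)}\geq c_0^2$, as required.

\medskip
\noindent{\em Positivity.} Consider the end of group $m$, and let $\chi$ be its sign. In terms of generation $m$, write $\chi=\sum s_\pi\chi_\pi$ with $s_\pi=\pm1$. The changes made during the group are very small compared with the noises of generation $m-1$, so $T\chi(y)=t_{m-1}+o(1)$. Hence
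\begin{equation}\label{positive}
\sum_\pi\big(|q_m(\pi)|-s_\pi q_m(\pi)\big)=t_m-t_{m-1}+o(1),
\end{equation}
and every term on the left is nonnegative.

For each $\chi_\pi\neq0$, let $S(\pi)$ and $\Xi(\pi)$ be the values of $S$ and $\Xi$ at one point where $\chi_\pi>0$. Then $S$ and $\chi\Xi$ are within $1/M$ of $\sum S(\pi)\chi_\pi$ and $\sum s_\pi\Xi(\pi)\chi_\pi$, respectively. By \eqref{TV} and \eqref{positive},
$$
T(\chi\Xi)(y)\geq\sum\Xi(\pi)|q_m(\pi)|-16n^2R'K_2^4(t_m-t_{m-1})-\frac{C_*}M-o(1).
$$
By \eqref{pointwise}, \eqref{TV} and $S\geq0$,
$$
\sum\Xi(\pi)|q_m(\pi)|\geq c_2\Big(TS(y)-\frac{C_*}M-\frac\sigma{16}\Big)-\frac{16n^2R'K_2^4C_*}{Q'}.
$$
Take expectations and average over $m$. The increments $t_m-t_{m-1}$ have sum at most $C_*$. For tests of type 1 the cost along $\phi_0$ is at most $CQ$. So by \eqref{holder} and Lemma \ref{inside}, each $I_0$ differs by $o(1)$ from the corresponding term of \eqref{start}. By Lemma \ref{transfer}, the mean of $\E\,TS(y)$ is then at least $3\sigma/8-o(1)$. Using \eqref{QM}, we find $m$ with
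$$
\E\,T(\chi\Xi)(y)\geq c_2\sigma/4=2n^2\kappa_2.
$$

Now apply Lemma \ref{transfer} to the tests of type 2, writing $I(e,\theta)$ for their $I_{l_0}$. As $|\cE|\leq n^2/2$, some $e$ satisfies
$$
\E\Big(I(e,\vartheta_m(e))-\frac1{Q'}\sum_\theta I(e,\theta)\Big)\geq\kappa_2.
$$
Since $\vartheta_m(e)$ is uniform, there are $\theta_1',\theta_2'$ with
$$
\big[\E\big(I(e,\theta_1')\,\big|\,\vartheta_m(e)=\theta\big)\big]^{\theta_1'}_{\theta_2'}\geq\kappa_2.
$$
The earlier history, and the candidates and register values of group $m$, are independent of $(\vartheta_m,(J_{m,l})_l)$. Fix them so that the inequality persists. This fixes the law of $v$ and the function $\phi$ to which $T$ is applied. As $\mu_v$ takes finitely many values, $T\phi(y)=\int G(u,y)\,d\lambda(u)$ for a finitely supported $\lambda$. There are only finitely many possible factors of $V$, signs, candidates, register values and tests. Let $\mathcal S$ consist of all the resulting measures $\pm\lambda$. This proves \eqref{concl} and Proposition \ref{key}. \qed

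\subsection{Construction of the function}

We now build levels $j=0,1,2,\dots$, marking their objects with the index $j$. Start with $Q_0=100$ and with $\eps_0,\sigma_0$ small in terms of $k$. Given level $j$, take $Q_{j+1}=Q_j'$, and take $\eps_{j+1}$ and $\sigma_{j+1}$ sufficiently small in terms of levels $0,\dots,j$. From here on, subscripts on $\eps$ and $\sigma$ refer only to levels.

\medskip
\noindent{\em Labels.} The sets $\Omega_j$ consist of finite trees, defined by induction on their height. A label of height $0$ is a colouring $\vartheta\in\Theta_j$. Any other label has the shape
\begin{equation}\label{label}
\omega=\big(\vartheta,\ (\mathbf p_e)_{e\in\cE_j},\ (\omega_l,m_l,i_l)_{l\leq n_j}\big).
\end{equation}
Here $\vartheta\in\Theta_j$, each $\mathbf p_e$ is a value of the planting of level $j+1$, each $\omega_l\in\Omega_{j+1}$ has smaller height, and each $(m_l,i_l)$ is a data slot of level $j+1$. In both cases $\vartheta_\omega=\vartheta$. The sets $\Omega_j$ are countable.

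Using the Fock space and the registers of level $j+1$, put
$$
\mathcal Z_j=\mathcal F_{N_{j+1}}\oplus\bigoplus_{m,\,i\leq n_{j+1}}\cR_{m,i}\oplus\bigoplus_m\cR_{m,n_{j+1}+1}\otimes\ell_2(\Omega_{j+1}).
$$
Let $\cO_j$ be the countable Hilbert sum obtained by iterating
$$
\cO_j=\ell_2(\Theta_j)\oplus\big(\mathcal Z_j^{\otimes\cE_j}\otimes\cO_{j+1}\big).
$$
For a label $\vartheta$ of height $0$ put $o_l=e_\vartheta$. For a label \eqref{label} put
$$
o_l(\omega)=\Big(\bigotimes_{e\in\cE_j}o_{l,e}\Big)\otimes o_{i_l}(\omega_l).
$$
The factors are defined as follows. Let $e=(l_1,l_2,l_3)$, $\theta=\vartheta(e)$ and $(\omega',m,i)=(\omega_{l_2},m_{l_2},i_{l_2})$. Taking $u,a,g$ from $\mathbf p_e$, we set
\begin{equation}\label{factors}
o_{l_1,e}=\gamma(u),\qquad o_{l_2,e}=a^\theta_{m,i},\qquad o_{l_3,e}=g^\theta_{m,i,\vartheta_{\omega'}}\otimes e_{\omega'},
\end{equation}
and $o_{l,e}=\gamma(0)$ for $l\notin e$.

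\medskip
\noindent{\em Functions.} For $z,x,x'\in\cO_j\otimes\cK$, define $z_e,x_e,x_e'$ as follows. Discard the component along $\ell_2(\Theta_j)$. Project the $e$-th factor $\mathcal Z_j$ onto its first, second or third summand, respectively. Absorb the other factors into $\cK$ by fixed unitary identifications, keeping the factor $\cO_{j+1}$ in the case of $x_e$. Then $z_e\in\mathcal F_{N_{j+1}}\otimes\cK$, and $(x_e,x_e')$ is a variable $w$ of level $j+1$.

By induction on $d$ we define, for every $j$, a datum with space $\cO_j$ and with the labels of height at most $d$. Call the resulting functions $F^\theta_{j,d}$, and extend them to all of $\ell_2(\Omega_j)$ by orthogonal projection. We set
$$
\Phi_{e,\theta}(z,x,x')=\sum_{\vartheta:\,\vartheta(e)=\theta}|x^{e_\vartheta}|^2|x'^{\,e_\vartheta}|^2+\int F^\theta_{j+1,d-1}(u,x_e,x_e')\,d\nu_{z_e}(u).
$$
Here $\nu$ comes from Lemma \ref{decode}, with the constant $c_1$ of level $j$. The integral is omitted if $d=0$.

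This datum is admissible when $\eps_{j+1}$ is small enough. For (A1) at $z$, replace the integral by $\sum_p\alpha_p(z_e')P^\theta_{u_p(z_e)}$, where $z'$ is the variable near $z$. By Proposition \ref{flat}(1), the error is at most $\eps_{j+1}$ times a constant of level $j$. Condition (A2) then follows from Proposition \ref{flat}(2).

For labels of height $0$, the first sum gives (A3). For the others, \eqref{factors} shows that $|z_e^{\gamma(u)}|\geq|z^{o_{l_1}(\omega)}|\geq c_1$. So $\nu_{z_e}$ has mass at least $1$ within distance $R_j\leq1/\eps_{j+1}$ of $u$. Now Proposition \ref{flat}(3) and \eqref{factors} give (A3).

Let $\varpi_j$ be the supremum over $d$ and $\theta$ of the moduli of continuity of $D^kF^\theta_{j,d}$. By Proposition \ref{flat}, $\|F^\theta_{j,d}\|_k\leq C$ and $\varpi_j\leq C\eps_j$. On balls of a fixed radius, $F^\theta_{j,d}$ is obtained from the functions $F^{\theta'}_{j+1,d-1}$ by sums, products and compositions with smooth maps. The number of these operations, and the bounds on the maps up to order $k+1$, depend only on level $j$. Hence there is a constant $L_j$ of level $j$ with
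$$
\varpi_j(t)\leq L_j\big(t+\varpi_{j+1}(L_jt)\big).
$$
We require $L_0\cdots L_j\,\eps_{j+1}\leq2^{-j}$. Iterating, we get $\limsup_{t\to0}\varpi_0(t)\leq C2^{-j}$ for every $j$.

Let $F$ be the pointwise limit of $F^1_{0,d}$ along a free ultrafilter on $d$. Then $F$ is $C^k$, with bounded and uniformly continuous derivatives. Its directional derivatives are the limits of those of $F^1_{0,d}$.

Let $X_j$ be the space of the variable $w$ of level $j$, with the factor $\cK$ in the data slots replaced by the span of one unit vector. Restrict $F$ to $\R^{N_0}\times B_{X_0}$. Multiply it by $\eta(4|w|)$, and by a smooth compactly supported function of $u$ equal to $1$ near $U_0$. This gives a function $f$ on the real Hilbert space $\R^{N_0}\times X_0$, with the support and regularity required in Theorem \ref{main}.

\subsection{End of the proof of Theorem \ref{main}}

Fix an open ball, centred at $0$, containing the closure of $U_0\times B_{X_0}$. We will show that no $g$ of class $C^{k+1}$ on this ball has $\|f-g\|_k\leq1/10$. This suffices. Indeed, if $D^kf-D^kg$ is uniformly small enough, adding a polynomial of degree less than $k$ to $g$ makes $\|f-g\|_k\leq1/10$. Theorem \ref{main} then follows by rescaling. So suppose that such a $g$ exists.

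An {\em ensemble} of level $j$ is a finitely supported probability on $\Omega_j$ under which $\vartheta_\omega$ is uniform. Ensembles $\mathfrak e_1,\dots,\mathfrak e_{n_j}$ of level $j+1$ have a {\em composite} of level $j$. It is obtained by choosing all the entries of \eqref{label} independently: $\vartheta$ and $(m_l,i_l)$ are uniform, $\mathbf p_e$ has the law of the planting, and $\omega_l$ has law $\mathfrak e_l$.

For countable ordinals $\alpha$ we define ultrafilters $\cU_{j,\alpha}$ on the ensembles of level $j$.
\begin{itemize}
\item $\cU_{j,0}$ is concentrated at the uniform measure on the labels of height $0$.
\item $\cU_{j,\alpha+1}$ is the image, under composition, of the $n_j$-fold Fubini product of $\cU_{j+1,\alpha}$. The first coordinate is the outermost.
\item For a limit $\alpha$, choose $\alpha_p\uparrow\alpha$, and let $\cU_{j,\alpha}$ be the limit of $\cU_{j,\alpha_p+1}$ along a free ultrafilter on $p$.
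\end{itemize}

For a function $G$ on $U_j\times B_{X_j}$, colours $\theta_1,\theta_2$ and an ensemble $\mathfrak e$, put
$$
s_m(\mathfrak e)=\sup_{\zeta\in\cK,\,|\zeta|=1}\ \frac1{n_j}\sum_i\E\Big[\cL_{a^\theta_{m,i}\otimes o_i(\omega)}\,\cL_{g^\theta_{m,i,\vartheta_\omega}\otimes e_\omega\otimes\zeta}\,G(u,0)\Big]^{\theta_1}_{\theta_2}.
$$
Here $\omega$ has law $\mathfrak e$ and is independent of the planting. We call $G$ {\em active} if $\|G\|_k\leq1$ and there are $\theta_1,\theta_2$ such that
\begin{equation}\label{active}
\lim_{\cU_{j,\alpha}}\frac1{M_j}\sum_ms_m(\mathfrak e)>\sigma_j\quad\text{for uncountably many }\alpha.
\end{equation}

For $G=f$, the fourth derivative in $s_m$ equals $A^1_{m,i,\vartheta_\omega}(u)(a^\theta,g^\theta)+O(\eps_0)$, by Proposition \ref{flat}(1). The main term is at least $1$ for $\theta=1$. For $\theta=2$ its expectation is at most $6/Q_0+o(1)$, since the form $A^\circ$ of colour $1$ is centred and, before conditioning, independent of colour $2$. So $s_m\geq1/2$ for $G=g$ and every ensemble. Thus $G_0=g/C$ is active at level $0$.

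\begin{lemma}\label{child}
If $G$ is active at level $j$, there is an active function at level $j+1$ of the shape
\begin{equation}\label{childform}
G'(u',y')=\int G\big(u,\ y_1+I\gamma(u')+I'y'\big)\,d\lambda'(u).
\end{equation}
Here $\lambda'$ is finitely supported with total variation at most $1$, $|y_1|\leq1/4$, and $I,I'$ are linear maps of norm at most $1/4$.
\end{lemma}

\begin{proof}
By the definition at limit ordinals, \eqref{active} holds for uncountably many successors $\alpha+1$. Fix one, and put $\cU=\cU_{j+1,\alpha}$. Choose almost optimal vectors $\zeta_m(\mathfrak e)$ in a fixed countable dense subset of the sphere of $\cK$.

Take an ensemble $\mathfrak e_{m,l}$ of level $j+1$ for each data slot of level $j$. Let $\mathfrak e^m$ be the composite of those in group $m$, and let $\omega^m$ be independent labels with laws $\mathfrak e^m$. Put
$$
\vartheta_m=\vartheta_{\omega^m},\qquad J_{m,l}b=b\otimes o_l(\omega^m),\qquad J_{m,n_j+1}b=b\otimes e_{\omega^m}\otimes\zeta_m(\mathfrak e^m).
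$$
Then \eqref{hyp} holds for almost all families $(\mathfrak e_{m,l})$, with respect to the lexicographic Fubini power of $\cU$. Apply Proposition \ref{key}. The objects $m$, $e=(l_1,l_2,l_3)$, $\theta_1'$, $\theta_2'$, $\lambda$ and the register values range over a finite set, so they are almost everywhere constant. Fix the ensembles preceding $(m,l_2)$ so that this remains true for almost all choices of the others.

In \eqref{concl}, fix all the entries of $\omega^m$ except $\vartheta(e)$, $\mathbf p_e$ and $(\omega_{l_2},m_{l_2},i_{l_2})$. By independence we can do this so that the inequality persists. By \eqref{factors}:
\begin{itemize}
\item The vectors $o_l$ with $l<l_2$ are fixed, except for the factor $\gamma(u')$ of $o_{l_1}$, where $u'$ comes from $\mathbf p_e$. Thus $y=y_1+I\gamma(u')$.
\item Writing $(\omega',m',i')=(\omega_{l_2},m_{l_2},i_{l_2})$, we have $o_{l_2}=a^\theta_{m',i'}\otimes o_{i'}(\omega')\otimes\xi_{m',i'}$, where the unit vector $\xi_{m',i'}$ depends only on the slot.
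\item We have $o_{l_3}=g^\theta_{m',i',\vartheta_{\omega'}}\otimes e_{\omega'}\otimes\zeta$ with $\zeta$ fixed, because no other triple ends in $(l_2,l_3)$.
\end{itemize}
The objects $y_1$, $I$ and $(\xi_{m',i'})$ involve only plantings, colours, slots, the vectors $\zeta$ of the earlier groups, and labels drawn from the ensembles already fixed. So they too range over a finite set, and are almost everywhere constant. The vector $\zeta$ need not be.

Define $I'$ on $X_{j+1}$ as follows. A vector $x$ in the data slot $(m',i')$ goes to $\frac14b_{m,l_2}\otimes x\otimes\xi_{m',i'}$ in slot $(m,l_2)$. A vector $x'$ in the certificate slots goes to $\frac14b_{m,l_3}\otimes x'$ in slot $(m,l_3)$, with $\cK$ identified with the factors that carry $\zeta$. Let $\Lambda_j\geq1$ bound the total variations of the measures in $\mathcal S_j$, and put $\lambda'=\lambda/(C\Lambda_j)$.

The function \eqref{childform} has $\|G'\|_k\leq1$. For $\cU$-almost every $\mathfrak e_{m,l_2}$, inequality \eqref{concl} says that the mean over $m'$ of $s_{m'}(\mathfrak e_{m,l_2})$, computed for $G'$ and $\theta_1',\theta_2'$, is at least $4^{-4}\kappa_2/(C\Lambda_j)$. This is a constant of level $j$, and we took $\sigma_{j+1}$ smaller. So $G'$ satisfies the inequality in \eqref{active} for the ordinal $\alpha$.

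Only countably many triples $(G',\theta_1',\theta_2')$ can arise in this way. One of them therefore serves for uncountably many $\alpha$.
\end{proof}

Lemma \ref{child} gives active functions $G_j$ at all levels. By \eqref{childform}, for $j\geq1$ the function $G_j$ is a combination, with coefficients of absolute sum at most $1$, of functions
$$
g\big(p+I_j\gamma(u)+I_j'y\big),\qquad p\in Y_j.
$$
Here $Y_j$ is finite, $\|I_j\|,\|I_j'\|\leq4^{-j}$, and every point of $Y_{j+1}$ is within $2\cdot4^{-j}$ of $Y_j$. So the closure of $\bigcup Y_j$ is a compact subset of the domain of $g$, and $D^{k+1}g$ is bounded on a neighbourhood of it. It follows that $\|D_u^{k+1}G_j\|\leq j$ for all large $j$.

For such $j$, Lemma \ref{param}(3) gives
$$
\Big|\int G_j(u,y)\,d(\mu_v-\mu_{v'})(u)\Big|\leq Cj\,\tau_j\,(1+\operatorname{diam}B_j)\qquad(v,v'\in B_j).
$$
The number $\tau_j$ was chosen after $B_j$ and $\sigma_j$. We may thus assume it so small that, by \eqref{LK}, the fourth derivatives at $y=0$ of the functions $\int G_j\,d\mu_v$ all lie within $\sigma_j/4$ of one fixed $4$-linear map. A fixed map contributes nothing to $s_m$, because the law of $(a^\theta,g^\theta)$ does not depend on $\theta$. Hence $s_m\leq\sigma_j/2$ for every ensemble, and $G_j$ is not active. This contradiction proves Theorem \ref{main}. \qed

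\end{document}
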